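\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\SLE}{SLE}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Three-point constants of interfaces in critical planar percolation}
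\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact asymptotics of the probability that three small disks are joined by prescribed numbers of interfaces in critical site percolation on the triangular lattice. After normalization by two-point probabilities, the limit is an explicit product of double Gamma functions. The formula holds for any numbers of interfaces, and also when the interfaces are weighted by their windings, with spins in an explicit range. In this setting it proves the extension of the imaginary DOZZ formula to non-diagonal fields conjectured by Jacobsen, Nivesvivat, Ribault and Roux (2025). The proof does not use Liouville quantum gravity. We twist the parafermionic observable of percolation by solutions of a hypergeometric equation, and obtain shift equations for the constants from Cauchy's theorem.
\end{abstract}

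\section{Introduction}

Critical percolation on the triangular lattice has a conformally invariant scaling limit, described by $\SLE_6$~\cite{Smi01,CN06}. Color the faces of the hexagonal lattice of mesh $\delta$ black or white, independently and with equal probabilities. An \emph{interface} in a domain is a path of edges that separates the two colors and runs from boundary to boundary. The cost of forcing several interfaces through a small disk is given by the arm exponents $\xi_N:=\frac{N^2-1}{12}$.

\begin{theorem}[Smirnov--Werner~\cite{SW01}]\label{thm:SW}
For even $N\ge2$, the limit as $\delta\to0$ of the probability that $N$ interfaces cross $\{\ve<|z|<1\}$ is $\ve^{\xi_N+o(1)}$ as $\ve\to0$.
\end{theorem}

In conformal field theory (CFT), the next quantities after the exponents are the three-point constants. This paper computes the constants that correspond to Theorem~\ref{thm:SW}.

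Indices $i$ are taken modulo $3$, and $\ii=\sqrt{-1}$. For $j\in\Z_{\ge0}^3$ set $N_i=j_{i+1}+j_{i-1}$ and $|j|=j_1+j_2+j_3$. We call $j$ \emph{admissible} if every $N_i$ is positive. Let $\beta=\sqrt{2/3}$, let $\Gamma_\beta$ be Barnes' double Gamma function with periods $\beta$ and $1/\beta$, and put
\[
g(t):=(2\pi)^{3t/4}\beta^{(3t^2-5t)/4}\big/\Gamma_\beta(t/\beta).
\]
This entire function satisfies $g(t+\frac23)=\Gamma(t)g(t)$ and has no zero in $\{\Re t>0\}$. For $a\in\C^3$ and $t\in\C$, let
\[
c(a):=g\big(\tfrac56+a_1+a_2+a_3\big)\prod_{i=1}^3g\big(\tfrac56+a_{i+1}+a_{i-1}-a_i\big),\qquad b(t):=g\big(2t+\tfrac23\big)g(2t+1).
\]
Given $j$ and $s\in\C^3$, set $a_i=\frac{N_i}6+\frac{s_i}2$ and $\bar a_i=\frac{N_i}6-\frac{s_i}2$ (the bar is not complex conjugation), and define
\begin{equation}\label{eq:omega}
\omega(j,s):=\frac{\sqrt{\Gamma(2/3)/\Gamma(1/3)}}{g(2/3)\,g(1)}\cdot\frac{c(a)\,c(\bar a)}{\prod_{i=1}^3\sqrt{b(a_i)\,b(\bar a_i)}}.
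\end{equation}

Remove from the plane the disks of radius $\ve$ around three distinct points $z_1,z_2,z_3$. Let $E_j$ be the event that, for each $i$, exactly $j_i$ interfaces join the disks around $z_{i+1}$ and $z_{i-1}$. Let $P_\ve(j)$ be the limit of $\P[E_j]$ as $\delta\to0$. In the same way, let $P_\ve(N)$ be the limiting probability that exactly $N$ interfaces join the disks of radius $\ve$ around $0$ and $1$.

\begin{theorem}\label{thm:main}
Let $j$ be admissible with $N_1,N_2,N_3$ even. Then
\[
\lim_{\ve\to0}\frac{P_\ve(j)}{\sqrt{P_\ve(N_1)P_\ve(N_2)P_\ve(N_3)}}=\omega(j,0)\prod_{i=1}^3|z_{i+1}-z_{i-1}|^{\xi_{N_i}-\xi_{N_{i+1}}-\xi_{N_{i-1}}}.
\]
\end{theorem}

The parity condition is needed for $E_j$ to be nonempty. For $j=(2,2,2)$ each disk carries four alternating arms, as a pivotal site does. The value of~\eqref{eq:omega} is then $1.77996\ldots$~\cite{JNRR}.

Theorem~\ref{thm:main} follows from a more general result that allows odd $N_i$ and records windings. From now on, unless stated otherwise, $(z_1,z_2,z_3)=(0,1,\infty)$, with local coordinates
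\[
u_1=z,\qquad u_2=1-1/z,\qquad u_3=1/(1-z).
\]
Remove the disks $B_i=\{|u_i|\le\ve\}$ and mark $N_i$ equally spaced points on $\partial B_i$. Consider the $O(1)$ loop model whose interfaces end at these points. It is percolation with boundary colors that switch at the marked points; see Section~\ref{sec:loop}.

An interface between two of the disks can be deformed into the real segment between them, with its endpoints sliding along the circles. Its \emph{winding at $B_i$} is the amount by which $\arg u_i$ decreases at its endpoint during this deformation. Let $\Theta_i$ be the sum of the windings at $B_i$, and set
\begin{equation}\label{eq:Z}
Z_\ve(j,s):=\lim_{\delta\to0}\E\Big[\mathbf 1_{E_j}\,e^{-\frac\ii2(s_1\Theta_1+s_2\Theta_2+s_3\Theta_3)}\Big].
\end{equation}
For the two-point function, take the annulus $\{\ve<|z|<1/\ve\}$ with $N$ equally spaced points on each circle. Let $\Theta$ be the total change of $\arg z$ along the interfaces, traversed inwards. Let $Z_\ve(N,\sigma)$ be the limit of $\E[e^{-\frac\ii2\sigma\Theta};\text{ all interfaces cross}]$.

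\begin{theorem}\label{thm:spin}
Let $j$ be admissible, and let $s$ belong to
\[
\cS:=\Big\{s\in\C^3:\ |\Re s_i|<1\text{ for all }i,\ \ \textstyle\sum_i(\Re s_i)^2<\frac43\Big\}.
\]
Then, with all square roots continued from $s=0$,
\[
\lim_{\ve\to0}\frac{Z_\ve(j,s)}{\sqrt{Z_\ve(N_1,s_1)Z_\ve(N_2,s_2)Z_\ve(N_3,s_3)}}=\omega(j,s).
\]
\end{theorem}

In the physics literature, the disk $B_i$ with its weight is the field $V_{(r_i,s_i)}$ with $2r_i=N_i$ legs. Fields without legs are called diagonal, and their three-point constant is the imaginary DOZZ formula~\cite{DV11,IJS16}. Jacobsen, Nivesvivat, Ribault and Roux~\cite{JNRR} conjectured a formula for all fields of all critical loop models, building on an ansatz from~\cite{NRJ24}. Further evidence is collected in~\cite{ACJ+}. Equation~\eqref{eq:omega} is their normalized constant $\omega_{123}$ for percolation; the elementary factor in the definition of $g$ cancels in it.

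The rigorous cases known before are due to Ang, Cai, Sun and Wu~\cite{ACSW}, who used Liouville quantum gravity (LQG). They treat conformal loop ensembles with diagonal fields and with the spinless two-leg field. In our notation, the case with three two-leg fields is $j=(1,1,1)$, $s=0$. To our knowledge, no general formula had been proved in any model for fields with more than two legs or with spin. For domains with two holes, LQG also gives the annulus formulas for percolation~\cite{SXZ24} and for Brownian motion~\cite{CFSX}. The questions in~\cite{CFSX} about the CFT behind such formulas were the starting point of this work.

\subsection{Proof strategy based on a twisted parafermionic observable}

Teschner~\cite{Tes95} derived the DOZZ formula by inserting a fourth, degenerate field. The four-point function is then hypergeometric, and its connection coefficients give shift equations for the three-point constant. Shift equations in the spins were derived for loop models in the physics papers~\cite{EI15,MR18}. Ribault~\cite{Rib26} pointed out that a second family, which changes the number of legs, is needed to determine the constants, and that it leads outside the set of integer conformal spins. We prove shift equations of this second kind.

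Our fourth field is the free end $w$ of an additional interface. Khristoforov and Smirnov~\cite{KS21} showed that configurations with such a free end come in triples, and used this to build a discrete holomorphic function; see also~\cite{KSS23}. The new step is to assign to each configuration the value at $w$ of a hypergeometric $1$-form, continued analytically along the additional interface. With the right exponents, every triple still cancels in the three-holed sphere. As in~\cite{DCS12}, we sum the local relations and never identify the observable itself. The result is that three contour integrals around the holes add up to zero. As the holes shrink, these integrals converge to three-point amplitudes with one leg more or one leg fewer.

The shifts change the spins, so oscillating weights are needed even for Theorem~\ref{thm:main}. We control them by growing the interfaces with a Dyson Brownian motion, for which the total winding is exactly Gaussian.

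The shift equations determine the constants up to a periodic entire function. To remove this function we shift down to a field with no legs, where the amplitude is a moment of a conformal radius. Koebe's theorem bounds the moment, and the bound forces the periodic function to be constant. This step also gives the following law.

\begin{theorem}\label{thm:cr}
Let $N\ge2$. Remove only $B_2$ and $B_3$, mark $N$ equally spaced points on each, and condition all $N$ interfaces to join $B_2$ to $B_3$. In the scaling limit, let $R$ be the conformal radius seen from $0$ of the component containing $0$ of the complement of the disks and the interfaces. If $\Re(t^2)<\frac49$, then
\[
\lim_{\ve\to0}\E\Big[R^{\frac1{12}-\frac34t^2}\Big]=\frac{y_N(t)}{y_N(1/3)},\qquad
y_N(t):=\prod_\pm\frac{g\big(\frac56+\frac N3\pm\frac t2\big)^2g\big(\frac56\pm\frac t2\big)^2}{g\big(\frac23\pm t\big)}.
\]
\end{theorem}

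\subsection{Outlook}
\begin{itemize}
\item The conjecture of~\cite{JNRR} also covers interfaces that return to their own disk after enclosing another one, and other loop weights. We treat neither. The set $\cS$ contains all real spins with $\max_i|s_i|<\frac23$, and those with a single nonzero entry in $(-1,1)$. We expect that its quadratic condition can be dropped.
\item It is proposed in~\cite{CFSX} to relate non-intersecting Brownian motions to the imaginary DOZZ formula. The intersection exponent of $k$ Brownian paths is $\xi_{2k}$~\cite{LSW01}, so~\eqref{eq:omega} with even $j$ is the natural candidate, up to an overall factor. We do not prove this.
\end{itemize}

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:pre} collects the percolation background. Section~\ref{sec:asym} constructs the three-point amplitudes and reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:spin}. Section~\ref{sec:solve} proves Theorems~\ref{thm:spin} and~\ref{thm:cr} from the shift equations, which are derived in Section~\ref{sec:shift}. Appendix~\ref{sec:app} proves a continuity estimate.

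\section{Preliminaries}\label{sec:pre}

We write $e_1,e_2,e_3$ for the standard basis vectors and set
\[
x(N,\sigma):=\frac{N^2-1}{12}+\frac34\sigma^2.
\]
The letter $\eta$ denotes an arbitrarily small positive number. Constants may depend on $\eta$ and on the number of marked points, and they are locally uniform in the spins.

\subsection{The loop model and its scaling limit}\label{sec:loop}

A lattice domain is a connected set of vertices of the hexagonal lattice, each with its three half-edges. Mark an even number of midpoints of edges. A \emph{configuration} is a set of half-edges with odd degree at the marked midpoints, and with even degree at all other midpoints and at all vertices. It consists of disjoint closed loops and of interfaces that pair the marked points. We call any piece of these curves a \emph{strand}. The $O(1)$ loop model is the uniform measure on configurations.

The number of configurations does not depend on the marked points, since they form a coset of the cycle space. The measure is invariant under adding the boundary of a hexagon. So in a simply connected region it is the law of the color boundaries of percolation, with boundary colors that switch at the marked points. Given initial pieces of the interfaces, the rest is the loop model on the remaining graph, with the tips marked. We use three standard facts.

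\begin{enumerate}[(F1)]
\item \emph{Scaling limit.} Let $D$ be the complement in the sphere of finitely many disjoint continua, with distinct marked prime ends. Suppose that marked lattice domains converge to $D$ in the Carath\'eodory sense. Then the interfaces, their homotopy classes and their complementary components converge in law, and the limit is conformally invariant. Each interface is locally an $\SLE_6$ until it hits another boundary component or disconnects another marked point. For simply connected domains see~\cite{Smi01,CN06,CN07}, and see~\cite{KS17} for uniformity in the domain. The general case follows because an interface can be explored in a tight number of steps, each inside a simply connected subdomain.

\item \emph{Arm bounds.} In the scaling limit, $k\ge1$ strands cross a round annulus of ratio $\varrho<1$ with probability at most $C\varrho^{\xi_k-\eta}$. At a smooth boundary, three strands cross a half-annulus with probability at most $C\varrho^{1-\eta}$, and four with probability at most $C\varrho^{2-\eta}$~\cite{SW01}. The configurations in separated annuli are independent. If the annulus surrounds an odd number of marked points, the first bound follows by color switching: sum over the position of one strand, and compare the $k-2$ remaining arms in the slit annulus with those of ordinary percolation. By the bound for $k=3$, an interior marked point is the limit of a small hole with one marked point.

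\item \emph{Crossing numbers.} The number of strands crossing a fixed annulus exceeds $k$ with probability at most $Ce^{-k^2/C}$, uniformly in the mesh~\cite{Aiz97}. In a domain bounded by circles, the windings of a simple arc and the word length of its homotopy class are bounded by a constant times one plus its number of crossings of finitely many fixed annuli. They therefore have all exponential moments, uniformly over compact families of domains. For holes of radius $\ve$, summing over dyadic scales gives $\E[e^{q|\vartheta|}]\le C\ve^{-Cq}$ for each winding $\vartheta$ and $q\in[0,1]$.
\end{enumerate}

\subsection{Holes and lifted angles}

Fix $\rho_0=1/100$. A \emph{hole} at $z_i$ is a continuum containing $z_i$ whose complement, in the coordinate $u_i$, is the image of $\{|\zeta|>1\}$ under a conformal map $f$ with $f(\zeta)\sim\rho\zeta$ at infinity and $0<\rho\le\rho_0$. We call $\rho$ its \emph{capacity}. By Koebe's theorem the hole lies in $\{|u_i|\le4\rho\}$, and $|f(\zeta)-\rho\zeta|\le C\rho$. Marked points are prime ends $f(e^{\ii\theta_k})$. We write $r(\theta)$ for the smallest gap between their angles, and
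\[
V(\theta):=\prod_{k<l}|e^{\ii\theta_k}-e^{\ii\theta_l}|^{1/3}.
\]

The function $\arg f^{-1}(u)-\arg u$ has a single-valued branch vanishing at infinity, so windings are defined for general holes by using $\arg f^{-1}$ in place of $\arg u_i$. The \emph{lifted angle} of an endpoint on hole $i$ is its winding if the interface goes to hole $i+1$, and its winding plus $\pi$ if it goes to hole $i-1$. It is a real representative of the angle of that marked point.

A system of disjoint arcs joining distinct holes can be deformed into parallel copies of the three real segments. Hence on $E_j$ the lifted angles at hole $i$ satisfy $\theta_1<\dots<\theta_{N_i}<\theta_1+2\pi$. The first $j_{i-1}$ of them lead to hole $i+1$, and the last $j_{i+1}$ lead to hole $i-1$. Their sum is $\Theta_i+\pi j_{i+1}$.

\section{Three-point amplitudes from Dyson Brownian motion}\label{sec:asym}

Fix an admissible $j$ and write $x_i=x(N_i,s_i)$. For holes $H=(H_1,H_2,H_3)$ with capacities $\rho_i$ and marked angles $\theta^i$, let $Z(H,\theta)$ be defined by the right side of~\eqref{eq:Z}.

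\begin{theorem}\label{thm:asym}
There is a holomorphic function $W(j,\cdot)$ on $\cS$ with $W(j,0)>0$ such that the following holds. For $s\in\cS$, the quantity $\prod_i\rho_i^{-x_i}Z(H,\theta)$ is bounded over all marked holes with $\rho_i\le\rho_0/e$, and
\[
\prod_i\rho_i^{-x_i}\,Z(H,\theta)-W(j,s)\prod_iV(\theta^i)\longrightarrow0
\]
uniformly as $\max_i\rho_i\to0$. The same holds for two holes, with coordinates $z$ and $1/z$, for $N\ge1$ and $|\Re\sigma|<1$. We denote that limit by $A(N,\sigma)$.
\end{theorem}

Complex conjugation reverses all windings, so $W(j,-s)=W(j,s)$. By conformal invariance, $W$ is invariant under cyclic permutation of the indices. Clearly $A(1,0)=1$.

\subsection{Growing the holes}

Consider the diffusion
\begin{equation}\label{eq:sde}
d\theta_k=\sqrt{6/N}\,dB_k+\frac1N\sum_{l\ne k}\cot\Big(\frac{\theta_k-\theta_l}2\Big)dt,\qquad 1\le k\le N,
\end{equation}
killed at the first time $t_*$ when two of the points $e^{\ii\theta_k}$ collide. Put $\Sigma_t=\sum_k\theta_k(t)$. Starting from hole $i$, with $N=N_i$, run the radial Loewner chain towards $u_i=\infty$ in which each of these points grows at rate $1/N$. The hole has capacity $\rho_ie^t$ at time $t$. Let $(H_t,\theta_t)$ be the resulting triple of marked holes.

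\begin{lemma}\label{lem:grow}
If $\rho_ie^t\le\rho_0$, then $Z(H,\theta)=\E\big[Z(H_t,\theta_t)e^{\frac\ii2s_i(\Sigma_t-\Sigma_0)};\,t<t_*\big]$.
\end{lemma}

\begin{proof}
By (F1) and (F3), $Z$ is continuous, and it is bounded when the capacities are bounded below. Fix $r>0$ and stop when a gap falls to $r$. By (F1) and the locality of $\SLE_6$~\cite{LSW01}, a single interface is a radial $\SLE_6$ up to that time. Its angle moves as $\sqrt6B$, and the other angles follow the Loewner flow. Lifted angles vary continuously during the growth, so the total winding of the remaining interfaces is $\Theta_i+\Sigma_t-\Sigma_0$. The domain Markov property now gives the stopped identity for the growth of one interface.

Grow the $N$ interfaces in turn, each for time $1/n$. As $n\to\infty$ the angles converge to~\eqref{eq:sde}, and the holes converge with them. This gives the stopped identity for simultaneous growth. Finally let $r\to0$. Two marked points at distance $r$ are joined to each other with probability tending to $1$, by the Russo--Seymour--Welsh (RSW) estimates. So the stopped part contributes nothing in the limit.
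\end{proof}

For a function $F$ of the set $\{e^{\ii\theta_k}\}$, define
\[
Q_tF(\theta):=\E_\theta\big[F(\theta_t)e^{\frac\ii2\sigma(\Sigma_t-\Sigma_0)};\,t<t_*\big],\qquad\langle F\rangle:=\int FV^3\,d\theta\Big/\int V^4\,d\theta .
\]
The change of measure in the next proof is the one used for multiple radial SLE~\cite{Car03,HL21}.

\begin{lemma}\label{lem:dyson}
Let $|\Re\sigma|<1$ and $x=x(N,\sigma)$. Then $|e^{xt}Q_tF-\langle F\rangle V|\le Ce^{-t/C}\|F\|_\infty$ for $t\ge0$. If $\sigma$ is imaginary and $t\ge1$, then $Q_t(1/r)\le Ce^{-xt}$.
\end{lemma}

\begin{proof}
We may assume $t\ge1$. With $\theta_{kl}=(\theta_k-\theta_l)/2$, we have the identity
\[
\sum_k\Big[\Big(\sum_{l\ne k}\cot\theta_{kl}\Big)^2-\sum_{l\ne k}\csc^2\theta_{kl}\Big]=-\frac{N(N^2-1)}3.
\]
It shows that $e^{\xi_Nt}V(\theta_t)$ is a martingale, which vanishes at $t_*$. Weighting by it doubles the drift in~\eqref{eq:sde} and removes the killing. If $\E^*$ denotes the weighted law, then
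\[
Q_tF=e^{-\xi_Nt}\,V\cdot\E^*\big[(F/V)(\theta_t)e^{\frac\ii2\sigma(\Sigma_t-\Sigma_0)}\big].
\]

Under $\E^*$, $\Sigma$ is a Brownian motion of variance $6t$. It is independent of the centered vector $\theta^\circ=(\theta_k-\Sigma/N)_k$, which is a reversible diffusion on a bounded simplex with invariant density proportional to $V^4$. The derivative of $\cot(\cdot/2)$ is at most $-\frac12$, so two copies of $\theta^\circ$ driven by the same noise approach each other at rate $e^{-t}$. This gives a spectral gap of at least $1$ and the Harnack inequality of~\cite{Wan97}. Since the simplex is bounded, the transition density of $\theta^\circ$ with respect to its invariant law is $1+O(e^{-t})$, uniformly for $t\ge1$. The second claim follows because $V^3/r$ is bounded.

For the first claim, expand $F=\sum_{n\in\Z}F_n(\theta^\circ)e^{\ii n\Sigma/N}$. The expectation over $\Sigma$ multiplies the $n$th term by $\exp(-\frac34(\sigma+2n/N)^2t)$. The term $n=0$ gives $\langle F\rangle V$. Nonzero multiples of $N$ decay faster because $|\Re\sigma|<1$. For the other $n$, invariance of $F$ under cyclic relabeling gives $\int F_nV^3\,d\theta^\circ=0$. These terms gain a factor $e^{-t}$, which suffices because $\frac34(\Re\sigma)^2<1$.
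\end{proof}

We also need to know that $Z$ depends weakly on the early part of the growth. The next lemma is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:lip}
Let $H$ and $H'$ consist of holes of capacity $\rho_0$, whose maps satisfy $|f_i-f_i'|\le d$ on $\{|\zeta|\ge2\}$. Give them the same marked angles, with smallest gap $r$. Then $|Z(H,\theta)|\le C$ and $|Z(H,\theta)-Z(H',\theta)|\le Cd^{1-\eta}/r$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:asym}}

Grow hole $i$ for time $T_i=\log(\rho_0/\rho_i)\ge1$, and apply Lemma~\ref{lem:grow} to each hole. Its final map factors as $f_{T_i}=f_t\circ\phi_{t,T_i}$, where $\phi_{t,T_i}$ depends only on the driving process on $[t,T_i]$. For an integer $L\ge1$, put $f_i^L=\rho_0e^{-L}\phi_{T_i-L,T_i}$ if $L<T_i$, and $f_i^L=f_{T_i}$ otherwise. This replaces the hole at time $T_i-L$ by a round disk, and $|f_i^L-f_{T_i}|\le Ce^{-L}$.

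Let $Z^L$ be the value of $Z$ for the holes $f_i^L$ with the final angles, and let $Z^0=0$. The final value of $Z$ is $\sum_{L\ge1}(Z^L-Z^{L-1})$, and Lemma~\ref{lem:lip} gives $|Z^L-Z^{L-1}|\le Ce^{-(1-\eta)L}/r$. Apply the Markov property at the times $t_i=\max(T_i-L,0)$. We obtain
\begin{equation}\label{eq:tele}
Z(H,\theta)=\sum_{L\ge1}(Q_{t_1}\otimes Q_{t_2}\otimes Q_{t_3})F_L(\theta),
\end{equation}
where $F_L$ is the weighted expectation of $Z^L-Z^{L-1}$ over the remaining times. Taking absolute values replaces $s_i$ by $\ii\Im s_i$, so the second part of Lemma~\ref{lem:dyson} gives
\[
\|F_L\|_\infty\le Ce^{-(1-\eta)L}\prod_ie^{-x(N_i,\ii\Im s_i)(T_i-t_i)}.
\]
Now $\Re x_i=x(N_i,\ii\Im s_i)+\frac34(\Re s_i)^2$. By the first part of Lemma~\ref{lem:dyson}, the $L$th term of~\eqref{eq:tele}, multiplied by $\prod_ie^{x_iT_i}$, has modulus at most
\[
C\exp\Big(-\Big(1-\eta-\tfrac34\textstyle\sum_i(\Re s_i)^2\Big)L\Big).
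\]
This is summable for $s\in\cS$ and small $\eta$, which proves the bound.

For fixed $L<\min_iT_i$, the function $F_L$ does not depend on the initial holes. So the normalized $L$th term converges uniformly to a constant times $\prod_iV(\theta^i)$, and dominated convergence gives the limit. It is holomorphic because $Z$ is entire in $s$ and the bound is locally uniform. For $s=0$, RSW bounds the final value of $Z$ below when all final gaps are bounded below. Lemma~\ref{lem:dyson} then gives $W(j,0)>0$.

For two holes, $Z$ depends only on the modulus of the annulus and on its marked points. Uniformizing the annulus changes the logarithm of the ratio of its radii, and the lifted angles, by $O(\max_i\rho_i)$. So it suffices to treat round annuli. By scaling we may give one hole capacity $\rho_0$ and grow only the other. The argument above then needs only $|\Re\sigma|<1$. It gives the bound, and a uniform limit of the form $V(\theta^1)\Psi(\theta^2)$. Exchanging the two circles by $z\mapsto1/z$ shows that $\Psi$ is a multiple of $V$. \qed

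\subsection{Other boundary conditions: proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:spin}}

Let hole $i$ now be a disk of radius comparable to $\ve$. It either carries a fixed number of marked points, with the parity of $N_i$, or all three holes have the free boundary conditions of Theorem~\ref{thm:main}. The event $E_j$ and the windings $\Theta_i$ refer to the interfaces that join distinct holes.

Follow all interfaces from hole $i$ until they return to it or leave the concentric disk that is $2^m$ times larger. Let $m_i$ be the least $m\ge0$ for which at most $N_i$ of them leave. Call the exploration \emph{good} if exactly $N_i$ leave and the larger disk lies in $\{|u_i|\le\rho_0/10\}$. It then produces a new marked hole $(H_i,\theta^i)$ of capacity $\rho_i$. On $E_j$, the total windings at the old and new holes differ by a quantity $\Theta_i'$ determined by the exploration.

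\begin{lemma}\label{lem:mix}
Let $s\in[-\frac1{10},\frac1{10}]^3$. Let $\chi_i$ be determined by the $i$th exploration, with $|\chi_i|\le1$. As $\delta\to0$ and then $\ve\to0$,
\[
\prod_i\ve^{-x_i}\,\E\Big[\mathbf 1_{E_j}\prod_i\chi_ie^{-\frac\ii2s_i\Theta_i}\Big]=W(j,s)\,\alpha_1\alpha_2\alpha_3+o(1),
\]
where $\alpha_i:=\E[\chi_ie^{-\frac\ii2s_i\Theta_i'}(\rho_i/\ve)^{x_i}V(\theta^i);\ \text{good}]$ stays bounded. The same holds for two holes.
\end{lemma}

\begin{proof}
Given three good explorations, the rest is the loop model outside the $H_i$. For free boundary conditions this holds because the colors in each explored region can be flipped independently. On the event $\max_im_i\le m$, (F1) and compactness let us replace the conditional expectation by its scaling limit. Theorem~\ref{thm:asym} then gives the claim on this event.

By (F2), $\P[m_i>m]\le C2^{-m(\xi_{N_i+2}-\eta)}$ in the limit. Also $\rho_i\le C2^{m_i}\ve$ and $\xi_{N_i+2}-x_i>\frac12$. So $\alpha_i$ is bounded, and by the bound in Theorem~\ref{thm:asym} the good explorations with $\max_im_i>m$ contribute an amount that tends to $0$ as $m\to\infty$. If $E_j$ occurs and exploration $i$ is not good, then $N_i+2$ strands reach a macroscopic distance from hole $i$. This is negligible by (F2).
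\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorem~\ref{thm:spin}]
Let $u_i$ be the M\"obius map sending $(z_i,z_{i+1},z_{i-1})$ to $(0,1,\infty)$, and center the lattice disks at hexagons. Apply Lemma~\ref{lem:mix} with $s=0$ and $\chi_i=1$. Let $\alpha(N)$ be the constant of that lemma computed in the Euclidean coordinate. It does not depend on the center, and it is bounded below by RSW. Changing coordinates gives $\alpha_i=|u_i'(z_i)|^{\xi_{N_i}}\alpha(N_i)+o(1)$. For two holes at distance $1$ we get $\ve^{-2\xi_N}P_\ve(N)=A(N,0)\alpha(N)^2+o(1)$.

The factors $\alpha(N_i)$ cancel in the ratio, which therefore tends to
\[
\frac{W(j,0)}{\prod_i\sqrt{A(N_i,0)}}\prod_i|u_i'(z_i)|^{\xi_{N_i}},\qquad\text{where}\quad|u_i'(z_i)|=\frac{|z_{i+1}-z_{i-1}|}{|z_i-z_{i+1}||z_i-z_{i-1}|}.
\]
The first factor is $\omega(j,0)$ by Theorems~\ref{thm:asym} and~\ref{thm:spin}.
\end{proof}

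\section{Proof of Theorem~\ref{thm:spin} via shift equations}\label{sec:solve}

By Theorem~\ref{thm:asym}, we must show that $W(j,s)=\omega(j,s)\prod_i\sqrt{A(N_i,s_i)}$. Let $\cQ=\{s:|\Re s_i|<\frac12\text{ for all }i\}$ and $v_m=\frac13(e_{m+1}+e_{m-1})$. Define
\[
W_0(j,s):=\frac{c(a)c(\bar a)}{\prod_ig(2a_i+1)g(2\bar a_i+1)},\qquad\varphi(j,s):=\frac{W(j,s)}{W_0(j,s)}.
\]
The function $W_0$ has no zero or pole on $\cQ$.

\begin{proposition}\label{prop:shift}
There is a constant $\varkappa\ne0$ such that $\varphi(j+e_m,s+v_m)=\varkappa\,\varphi(j,s)$ whenever $j$ is admissible and $s,s+v_m\in\cQ$.
\end{proposition}

The second input concerns a point with no legs. In the setting of Theorem~\ref{thm:cr}, but without conditioning, define windings by treating $0$ as a puncture. For imaginary $s_2,s_3$, let $\sm_\ve$ be the law of $R$ weighted by the nonnegative variable
\[
\mathbf 1_{E_{(N,0,0)}}\prod_{i=2,3}\frac{e^{-\frac\ii2s_i\Theta_i}}{\ve^{x(N,s_i)}V(\theta^i)},
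\qquad\text{and put}\qquad Y_\ve(t):=\int R^{-x(0,t)}\,\sm_\ve(dR).
\]

\begin{lemma}\label{lem:tail}
The measure $\sm_\ve$ is supported on $(0,4]$, and $\sm_\ve(0,\varrho]\le C\varrho^{1/4-\eta}$ uniformly in small $\ve$.
\end{lemma}

\begin{proof}
The component of $0$ is simply connected and omits $1$ and $\infty$, so $R\le4$ by Koebe's theorem. If $R\le\varrho$ with $\varrho$ small, then an interface comes within distance $\varrho$ of $0$. The proof of Lemma~\ref{lem:grow} is unchanged if we insert a continuous cutoff for that event. Grow holes $2$ and $3$ to capacity $\rho_0$. By Lemma~\ref{lem:dyson} the growth contributes at most $C\prod_{i=2,3}\ve^{x(N,s_i)}$. In the remaining domain, two strands must reach from distance $2\varrho$ of $0$ to distance $\frac14$. Now use (F2), (F3) and H\"older's inequality. Without the cutoff, the same argument bounds the total mass.
\end{proof}

For $N\ge1$, let $a$ and $\bar a$ be built from $(N_1,N_2,N_3)=(1,N,N)$ and $s$, and set
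\[
U_N(s):=\Gamma(2a_1)\Gamma(2a_1+1)\,\frac{c(a-e_1/3)}{c(a+e_1/3)}\,W\big((N-1,1,1),\,s+e_1/3\big).
\]

\begin{proposition}\label{prop:base}
\begin{enumerate}[(i)]
\item $A(N,\sigma)=U_N(0,\sigma,\sigma)$ for $N\ge1$ and $|\Re\sigma|<\frac12$.
\item Let $N\ge2$. If $s_1<0$ and $s_2,s_3\in\ii\R$ are small enough, then $A(1,s_1)\lim_{\ve\to0}Y_\ve(s_1-\frac13)=U_N(s)$.
\item $A(2,\frac13)=W((0,1,1),e_1/3)$.
\end{enumerate}
\end{proposition}

Both propositions are proved in Section~\ref{sec:shift}. We first use them to finish the proofs of the theorems.

\subsection{Reduction to a periodic function}

\begin{lemma}\label{lem:periodic}
There is an entire function $\Phi$ on $\C^3$, with periods $v_1,v_2,v_3$ and invariant under cyclic permutations, such that $W(j,s)=\varkappa^{|j|}\Phi(a)W_0(j,s)$ for admissible $j$ and $s\in\cS$.
\end{lemma}

\begin{proof}
The function $\varkappa^{-|j|}\varphi(j,s)$ is even in $s$. By Proposition~\ref{prop:shift} it is invariant under the moves $(j,s)\mapsto(j+e_m,s\pm v_m)$ within $\cQ$. Let $\Lambda$ be the lattice spanned by the $v_m$. Since $2a=s+\sum_mj_mv_m$, the moves preserve $a$ modulo $\Lambda$. Every point of $\R^3$ is within sup-distance $\frac13$ of $\Lambda$, so the values of $a$ with $s\in\cQ$ cover $\C^3/\Lambda$.

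Suppose $(j,s)$ and $(j',s')$ give the same $a$ modulo $\Lambda$. Then $s'\in s+\Lambda$. The set $(s+\Lambda)\cap\cQ$ is one parity class of a box in $s+\frac13\Z^3$ with at least two points on each side. In every $2\times2\times2$ sub-box, this class consists of one corner and three points joined to it by steps $\pm v_1,\pm v_2,\pm v_3$. So we can move $s$ and $s'$ to the same such corner. The two vectors $j$ are then congruent modulo $2$. Going back and forth along $v_m$ adds $2e_m$, so we can make them equal.

Hence $\varkappa^{-|j|}\varphi$ is a well-defined holomorphic function of $a\in\C^3/\Lambda$. The identity extends from $\cQ$ to $\cS$ by analyticity.
\end{proof}

Note that $\Phi$ has period $\frac23$ in each variable. Put $\psi(t)=\Phi(\frac12,t,t)$, which has period $\frac13$, and $h(t)=g(2t+\frac23)/g(2t+1)$. Lemma~\ref{lem:periodic} gives
\begin{equation}\label{eq:U}
U_N(s)=\varkappa^{N+1}\Phi(a+e_1/3)\,\frac{\Gamma(2a_1)\,c(a-e_1/3)\,c(\bar a)}{\prod_ig(2a_i+1)g(2\bar a_i+1)}.
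\end{equation}
We have $c(-\frac16,t,t)=g(\frac23)^2b(t)$ and $c(\frac16,t,t)=g(1)^2b(t)$. So Proposition~\ref{prop:base}(i) becomes, for $|\Re\sigma|<1$,
\begin{equation}\label{eq:A}
A(N,\sigma)=C_0\,\varkappa^{N+1}\,\psi\big(\tfrac N6+\tfrac\sigma2\big)\,h\big(\tfrac N6+\tfrac\sigma2\big)\,h\big(\tfrac N6-\tfrac\sigma2\big),\qquad C_0:=\Gamma(\tfrac13)g(\tfrac23)^2h(\tfrac16)^2.
\end{equation}
Since $A(2,0)>0$, we have $\psi(\pm\frac13)\ne0$.

\subsection{The periodic function is constant}

\begin{lemma}\label{lem:const}
The function $\Phi$ is constant.
\end{lemma}

\begin{proof}
Fix $N\ge2$ and small imaginary $s_2,s_3$. By Lemma~\ref{lem:tail}, the functions $Y_\ve$ are holomorphic and locally uniformly bounded on $\{\Re x(0,t)<\frac14\}=\{\Re(t^2)<\frac49\}$. They converge on an interval by Proposition~\ref{prop:base}(ii). By Vitali's theorem they converge on the whole region to a function $Y$. Dividing~\eqref{eq:U} by~\eqref{eq:A}, with $t=s_1-\frac13$, we find
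\begin{equation}\label{eq:Y}
Y(t)=C_1\,X(t)\,\frac{c(\frac t2,a_2,a_3)\,c(-\frac t2,\bar a_2,\bar a_3)}{g(\frac23+t)\,g(\frac23-t)},\qquad X(t):=\frac{\Phi(\frac t2,a_2,a_3)}{\psi(\frac t2)},
\end{equation}
where $C_1\ne0$ does not depend on $t$.

The function $X$ is meromorphic with period $\frac43$. The region $\{\Re(t^2)<\frac49\}$ contains the closed strip $\{|\Re t|\le\frac23\}$ except for the two points $\pm\frac23$. The factors $c$ have no zero in this strip, so $X$ has no pole there except possibly at $\pm\frac23$. These are not poles either, because $\psi(\pm\frac13)\ne0$. Hence $X$ is entire.

Now take $N=2$, and let $y=\Im t\to\pm\infty$ in the strip. Since $R\le4$, we have $|Y(t)|\le C4^{3y^2/4}$. Barnes' expansion~\cite{Bar01} gives
\[
\log g(\tfrac56+z)=\tfrac34z^2\log z+C_2z^2+C_3z+O(\log|z|)
\]
in vertical strips, with $C_2,C_3$ real. For $z=p+\ii q$ with $p$ bounded, $\Re(z^2\log z)=-q^2\log|q|-\pi p|q|+O(\log|q|)$.

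In the eight factors of the numerator in~\eqref{eq:Y}, the values of $|q|$ come in pairs $|y|/2\pm\text{const}$, and the values of $p$ sum to $\frac83$. In the two factors of the denominator, $|q|=|y|$ and the values of $p$ sum to $-\frac13$. The terms with $C_2$ and $C_3$ contribute $O(1)$. So the quotient has modulus $4^{3y^2/4}\exp(-\frac{5\pi}4|y|+O(\log|y|))$, and therefore
\[
|X(t)|\le\exp\big(\tfrac{5\pi}4|y|+O(\log|y|)\big).
\]
The nonconstant Fourier modes of period $\frac43$ grow at least like $e^{\frac{3\pi}2|y|}$ in one direction. Since $\frac54<\frac32$, their coefficients vanish and $X$ is constant.

By analyticity in $(a_2,a_3)$, the ratio $\Phi(a)/\psi(a_1)$ does not depend on $a_1$. Cyclic symmetry gives $\Phi(a)=C\psi(a_1)\psi(a_2)\psi(a_3)$. Then $\psi=C\psi(\frac12)\psi^2$, so $\psi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:spin} and~\ref{thm:cr}]
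It remains to find the two constants $\Phi$ and $\varkappa$. From $A(1,0)=1$ and~\eqref{eq:A} we get $C_0\Phi\varkappa^2h(\frac16)^2=1$. Consequently $A(2,\frac13)=\varkappa\,h(\frac12)/h(\frac16)=\varkappa/\Gamma(\frac43)$. Proposition~\ref{prop:base}(i) with $N=1$ and $\sigma=0$ gives
\[
W((0,1,1),e_1/3)=\frac{\Gamma(2/3)}{\Gamma(1/3)\Gamma(4/3)}.
\]
By Proposition~\ref{prop:base}(iii), $\varkappa=\Gamma(\frac23)/\Gamma(\frac13)$.

Since $\sum_iN_i=2|j|$, Lemma~\ref{lem:periodic} and~\eqref{eq:A} show that $W/\prod_i\sqrt{A(N_i,s_i)}$ is the second fraction in~\eqref{eq:omega} multiplied by
\[
\frac{\Phi}{(C_0\Phi\varkappa)^{3/2}}=\frac{h(1/6)}{C_0\sqrt\varkappa}=\frac{\sqrt\varkappa}{g(2/3)g(1)}.
\]
This proves Theorem~\ref{thm:spin}. The moment in Theorem~\ref{thm:cr} is $Y_\ve(t)/Y_\ve(\frac13)$ with $s_2=s_3=0$, so that theorem follows from~\eqref{eq:Y}.
\end{proof}

\section{Shift equations from a twisted observable}\label{sec:shift}

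In this section $j\in\Z_{\ge0}^3$ is arbitrary, and we mark $M_i:=N_i+1$ equally spaced points on $\partial B_i$. Their total number is odd, so we mark one more point $w$, in the domain or on its boundary. The interface that ends at $w$ is the \emph{tail}. An \emph{arch} is an interface with both ends on the same hole. We set
\[
a_i=\frac{M_i}6+\frac{s_i}2,\qquad\tau=e^{2\pi\ii/3},\qquad\lambda=-\tau=e^{-\pi\ii/3},\qquad\sn(\sigma)=2\cos\big(\pi\sigma-\tfrac\pi3\big).
\]
Whenever $M_i=1$ we assume $s_i\in[-\frac13,0]$, so that $|\sn(s_i)|\le1$.

\subsection{Hypergeometric forms}

Choose six numbers $\mu_i^\pm\in\{0,1\}$, exactly two of them zero, and put $\nu_i^\pm=\pm a_i-\frac16+\mu_i^\pm$. The six exponents sum to $3$, which is Fuchs' relation for $1$-forms. So there is a Riemann equation whose solutions near $z_i$ are spanned by
\[
f_i^\pm=u_i^{\nu_i^\pm}\big(1+O(u_i)\big)\frac{du_i}{u_i}.
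\]
We use the branches with $\arg u_i\in(0,\pi)$ on the upper half-plane. Assume that $s$ is \emph{generic}, meaning that none of the numbers $2a_i$ and $\frac12+a_1\pm a_2\pm a_3$ is an integer. For $\{i,l,m\}=\{1,2,3\}$ put
\[
K_{il}:=\frac{\Gamma(1+\nu_i^+-\nu_i^-)\,\Gamma(\nu_l^+-\nu_l^-)}{\prod_\pm\Gamma(\nu_i^++\nu_l^++\nu_m^\pm-1)}.
\]
Explicitly, $f_1^+=z^{\nu_1^+-1}(1-z)^{\nu_2^--1}\,{}_2F_1(z)\,dz$, with upper parameters $\nu_1^++\nu_2^-+\nu_3^\pm-1$ and lower parameter $1+\nu_1^+-\nu_1^-$. Also $\arg u_2=\pi$ on $(0,1)$. Gauss' connection formula and cyclic symmetry give
\[
f_i^+\equiv-e^{-\pi\ii\nu_{i+1}^-}K_{i,i+1}f_{i+1}^-\pmod{f_{i+1}^+},\qquad f_i^+\equiv-e^{\pi\ii\nu_i^+}K_{i,i-1}f_{i-1}^-\pmod{f_{i-1}^+}.
\]
In particular, no two of the $f_i^+$ are proportional. So there are nonzero numbers $\sfp_i$ such that the forms $G_i:=\sfp_if_i^+$ satisfy
\begin{equation}\label{eq:upper}
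G_1+\tau G_2+\tau^2G_3=0\quad\text{on the upper half-plane.}
\end{equation}
Define $\sfq_i$ by $G_{i+1}\equiv\sfq_if_i^-$ modulo $f_i^+$. Then $G_{i-1}\equiv\lambda^{-1}\sfq_if_i^-$ by~\eqref{eq:upper}, and hence
\begin{equation}\label{eq:q}
\sfq_{i+1}=-\lambda e^{-\pi\ii\nu_{i+1}^-}K_{i,i+1}\,\sfp_i,\qquad\sfq_{i-1}=-e^{\pi\ii\nu_i^+}K_{i,i-1}\,\sfp_i.
\end{equation}
One counterclockwise turn around $z_i$ multiplies $G_i$ by $\gamma_i:=e^{\pi\ii(N_i/3+s_i)}$.

\begin{lemma}\label{lem:lower}
Let $G_i^\downarrow$ be the continuation of $G_i$ to the lower half-plane through the segment $(z_i,z_{i+1})$. Then $\sum_i\tau^{-i}\lambda^{-j_{i-1}}e^{-\pi\ii s_{i-1}}G_i^\downarrow=0$.
\end{lemma}

\begin{proof}
Write $\wedge$ for the Wronskian. By~\eqref{eq:upper}, $(\tau^iG_i)\wedge(\tau^{i+1}G_{i+1})$ does not depend on $i$. Its monodromy around each $z_i$ is $e^{2\pi\ii(\nu_i^++\nu_i^-)}=\tau^{-1}$. So its continuation through $(z_i,z_{i+1})$ is $\tau^iD$, with $D\ne0$ independent of $i$.

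Put $L_i=\tau^iG_i^\downarrow$. The continuation of $\tau^{i+1}G_{i+1}$ through $(z_i,z_{i+1})$ is $\gamma_{i+1}L_{i+1}$, so $L_i\wedge L_{i+1}=\tau^iD/\gamma_{i+1}$. Any three solutions satisfy $\sum_i(L_{i+1}\wedge L_{i+2})L_i=0$. This gives $\sum_i\tau^{2i}\gamma_{i-1}^{-1}G_i^\downarrow=0$, and the claim follows from $N_{i-1}=|j|-j_{i-1}$.
\end{proof}

\subsection{The observable and its contour integrals}

\begin{definition}\label{def:obs}
To a configuration $\Omega$ we attach a germ $G[\Omega]$ of a holomorphic $1$-form at $w$. If an interface other than the tail is an arch, then $G[\Omega]=0$.

Otherwise, suppose that the tail starts on $B_i$. The other interfaces then form the pattern $E_{j+e_i}$. Extend their lifted angles at $B_i$ by $\theta_{k+N_i}=\theta_k+2\pi$. Choose any real representative $\theta_*$ of the angle at which the tail starts, and define $k\in\Z$ by $\theta_k<\theta_*<\theta_{k+1}$. If $N_i=0$, take $k=0$. Let $\Sigma_l$ be the sum of the lifted angles at $B_l$, including $\theta_*$ when $l=i$. Set
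\[
G[\Omega]:=\lambda^{k-j_{i-1}}\,\sn(s_i)^{\ell}\,e^{-\frac\ii2(s_1\Sigma_1+s_2\Sigma_2+s_3\Sigma_3)}\,G_i.
\]
Here $G_i$ is taken on the branch $\arg u_i=\theta_*$ at the start of the tail and is continued along the tail. The exponent $\ell$ is the number of closed loops that separate $B_i$ from the other two holes.
\end{definition}

Note that $\ell=0$ unless $M_i=1$. Replacing $\theta_*$ by $\theta_*+2\pi$ multiplies $G[\Omega]$ by $\lambda^{N_i}e^{-\pi\ii s_i}\gamma_i=1$, so the choice of $\theta_*$ does not matter. Let $F(w)$ be the limit of $\E[G[\Omega](w)]$ as $\delta\to0$. It exists by (F1) and (F3).

\begin{proposition}\label{prop:cauchy}
We have $\sum_i\oint_{\partial B_i}F=0$, where $\partial B_i$ is oriented by increasing $\arg u_i$.
\end{proposition}

\begin{proof}
Fix a vertex $v$, and let $w_1,w_2,w_3$ be the adjacent midpoints in counterclockwise order. Following~\cite{KS21}, group the configurations with $w\in\{w_1,w_2,w_3\}$ into triples $(\Omega_1,\Omega_2,\Omega_3)$ that agree away from the three half-edges at $v$. We claim that, as germs at $v$,
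\begin{equation}\label{eq:triple}
G[\Omega_1]+\tau G[\Omega_2]+\tau^2G[\Omega_3]=0.
\end{equation}
The common part of a triple contains one or three strands that end at $w_1,w_2,w_3$. If it contains one, the three germs are equal and~\eqref{eq:triple} holds. If it contains three, then in $\Omega_n$ the two strands not ending at $w_n$ are joined through $v$. We may assume that the common part contains no arch, since otherwise all terms vanish. There are four cases.

\emph{Case 1: two of the midpoints, say $w_2$ and $w_3$, are joined in the common part.} Then $\Omega_1$ has a closed loop through $v$, and in $\Omega_2$ and $\Omega_3$ the tail runs around this loop in the two directions. If the loop is contractible, the germs are equal. Otherwise it surrounds the hole $B_i$ where the tail starts, and $M_i=1$. The tail of $\Omega_2$ goes counterclockwise around $B_i$, so~\eqref{eq:triple} reads $\sn(s_i)+\tau e^{\pi\ii s_i}+\tau^2e^{-\pi\ii s_i}=0$. This is the definition of $\sn$.

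In the other cases the three strands end at marked points.

\emph{Case 2: all three end on the same hole.} Each $\Omega_n$ then has an arch other than the tail, and all terms vanish.

\emph{Case 3: two end on $B_i$ and one ends on $B_l$.} The term whose tail starts on $B_l$ vanishes. Let $B_m$ be the third hole. The two strands to $B_i$ cannot separate $B_l$ from $B_m$. That would force $M_i-2=(M_l-1)+M_m$, whereas $M_l+M_m-M_i=2j_i+1$. So together with an arc of $\partial B_i$ they bound a disk, and the arc contains no other marked point.

In the two remaining configurations we can therefore use the same lifted angles and the same branch of $G_i$. The index $k$ is larger by one when the tail starts at the larger angle. Counterclockwise around $v$ we meet the strand to $B_l$, then the one with the larger angle, then the one with the smaller angle. So~\eqref{eq:triple} reads $\tau\lambda+\tau^2=0$, which is true.

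\emph{Case 4: one strand ends on each hole.} Suppose first that the holes appear in the order $1,2,3$ around $v$. The three strands can then be deformed into the upper half-plane, while the other interfaces are deformed to the real segments. The strand at $B_i$ has the same lifted angle whichever strand it is joined to. Use this angle as $\theta_*$ when that strand is the tail. Then $k=j_{i-1}$ and the sums $\Sigma_l$ agree in the three terms, so~\eqref{eq:triple} is~\eqref{eq:upper}.

For the opposite order, deform the strands into the lower half-plane. The lifted angle at $B_i$ is then larger by $2\pi$ when the strand is joined to $B_{i-1}$ than when it is joined to $B_{i+1}$. Use the smaller value as $\theta_*$. For the tail from $B_i$ we get $k=0$, the branch $G_i^\downarrow$, and an additional $2\pi$ in $\Sigma_{i-1}$. So~\eqref{eq:triple} is Lemma~\ref{lem:lower}. This proves the claim.

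Now identify forms with their coefficients in the coordinate $z$, and let $F^\delta$ be the lattice observable. By~\eqref{eq:triple} and Taylor expansion at $v$, a triple contributes $O(\delta^2)$ to $\sum_n(w_n-v)G[\Omega_n](w_n)$. It contributes $O(\delta^3)$ if its three germs are equal, since $1+\tau^2+\tau^4=0$. The implicit constants have bounded second moments by (F3). Unequal germs require three strands from $v$ that reach the boundary or surround a hole. For $v$ away from the boundary, this has probability tending to $0$. Therefore
\[
\sum_v\sum_{n=1}^3(w_n-v)F^\delta(w_n)\longrightarrow0 .
\]
Interior midpoints cancel in this sum. Up to a constant factor, what remains is a Riemann sum for the integral of $F$ over the boundary.
\end{proof}

\subsection{The boundary terms}

For $w\in\partial B_i$, the tail either comes from another hole or is an arch. Split $\oint_{\partial B_i}F$ into these two parts, and divide each by $2\pi\ii\prod_l\ve^{x(M_l,s_l)}V(\theta^l)$. Call the results $I_i$ and $J_i$, respectively. Proposition~\ref{prop:cauchy} says that
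\begin{equation}\label{eq:sum}
\sum_{i=1}^3(I_i+J_i)=0.
\end{equation}
Since Definition~\ref{def:obs} uses lifted angles, we put $\wt W(j,s):=W(j,s)\exp(-\frac{\pi\ii}2\sum_is_ij_{i+1})$. We use~\eqref{eq:sum} in two situations.
\begin{enumerate}[(A)]
\item For some $i\ne l$ we have $\mu_i^+=\mu_l^-=0$, $M_i\ge2$ and $s-e_i/3\in(-\frac1{100},0)^3$.
\item We have $j=(N-1,0,0)$ and $\mu_1^+=\mu_1^-=0$, and $s$ is small. Either $s_1=0$ and $s_2=s_3<0$, or $N\ge2$, $s_1<0$ and $s_2,s_3\in\ii\R$.
\end{enumerate}

\begin{lemma}\label{lem:bdy}
In both situations the following hold for every $i$, as $\ve\to0$.
\begin{enumerate}[(a)]
\item If $\mu_i^-=1$ then $I_i\to0$. If $\mu_i^+=1$ then $J_i\to0$.
\item If $\mu_i^-=0$, then $I_i\to\sfq_i\lambda^{j_{i-1}}e^{\pi\ii M_i/6}\,\wt W(j+e_{i+1}+e_{i-1},s+e_i/3)$.
\item In situation (A), if $\mu_i^+=0$, then $J_i=\sfp_i\lambda^{-j_{i-1}}\alpha\,\wt W(j+e_i,s-e_i/3)+o(1)$. Here $\alpha$ is bounded and depends only on $(i,M_i,s_i,\ve)$.
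\item In situation (B), $e^{\pi\ii Ns_3/2}J_1/\sfp_1$ tends to $A(N,s_2)$ if $s_1=0$. If $s_1<0$, it equals $(A(1,s_1)+o(1))Y_\ve(s_1-\frac13)+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=M_i$ and $\sigma=s_i$.

(a) In $I_i$ there are $M+1$ strands from $B_i$ to a macroscopic distance, and in $J_i$ there are $M-1$. We bound absolute values by (F2). Imaginary parts of the spins cost only a small power of $\ve$, by (F3) and H\"older's inequality. Relative to $\prod_l\ve^{\xi_{M_l}}$, and up to this small loss, we get the following powers of $\ve$:
\[
\begin{array}{ll}
\text{the $f_i^-$ component of $I_i$:}&\mu_i^--\frac1{12}-\frac12\Re\sigma,\\[2pt]
\text{the $f_i^+$ component of $I_i$:}&\mu_i^++\frac M3-\frac1{12}+\frac12\Re\sigma,\\[2pt]
J_i:&\text{at least }\mu_i^+-\frac1{12}+\frac12\Re\sigma.
\end{array}
\]
On the same scale, the normalization has exponent $\frac34\sum_l\Re(s_l^2)$. This is close to $\frac1{12}$ in (A) and close to $0$ in (B), so (a) follows. The same bounds show that the $f_i^+$ component of $I_i$ is always negligible, and so are the corrections $O(u_i)$ in $f_i^\pm$. We drop them from now on.

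(b) Counting the tail as an interface, the configurations that contribute are those in $E_{j+e_{i+1}+e_{i-1}}$. Let $\theta_1<\dots<\theta_{M+1}$ be the lifted angles at $B_i$, and let $\theta_n$ be that of $w$. Use the lifted angle at the other end of the tail as $\theta_*$.

If $n=j_{i-1}+1-t$ with $t\ge0$, the tail comes from $B_{i+1}$, and $t$ parallel interfaces lie between it and the upper half-plane. It then carries $\lambda^tG_{i+1}$. If $n=j_{i-1}+2+t$, it comes from $B_{i-1}$ and carries $\lambda^{-t}G_{i-1}$. In both cases the $f_i^-$ component is $\lambda^{j_{i-1}+1-n}\sfq_if_i^-$. On the circle, $f_i^-$ is $\ve^{\nu_i^-}e^{\ii\nu_i^-\theta_n}\,\ii\,d\theta_n$ to leading order. Since $\nu_i^-=-\frac M6-\frac\sigma2-\frac16$,
\[
\lambda^{1-n}e^{\ii\nu_i^-\theta_n}e^{-\frac\ii2\sigma\sum_{k\ne n}\theta_k}
=e^{-\frac\ii2(\sigma+\frac13)\sum_k\theta_k}\;e^{\pi\ii M/6}\prod_{k\ne n}\frac{(1-e^{\ii(\theta_k-\theta_n)})^{1/3}}{|1-e^{\ii(\theta_k-\theta_n)}|^{1/3}},
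\]
with principal cube roots. Here we used that $\arg(1-e^{\ii\phi})=(\phi\mp\pi)/2$ for $\pm\phi\in(0,2\pi)$.

The last product depends only on the positions of the marked points. So Theorem~\ref{thm:asym} applies with spins $s+e_i/3$, uniformly in $w$. The factors of $V$ that involve $w$ cancel the denominators. The powers of $\ve$ match because $\nu_i^-+x(M+1,\sigma+\frac13)=x(M,\sigma)$. Finally, $\prod_{k\ne n}(1-e^{\ii\theta_k}/\zeta)^{1/3}$ is holomorphic in $|\zeta|>1$ and equals $1$ at infinity. Its mean over the circle is therefore $1$, which gives (b).

(c) The tail joins $w$ to a neighboring marked point, and the other interfaces form $E_{j+e_i}$. Let $\Sigma'$ be the sum of their lifted angles at $B_i$. Let $\theta_w$ be the angle of $w$, continued from $\theta_*$ along the tail. The factors that belong to $B_i$ are
\[
\sfp_i\lambda^{-j_{i-1}}\ve^{\nu_i^+}\,\chi\,e^{-\frac\ii2(\sigma-\frac13)\Sigma'}\,\ii\,d\theta_w,\qquad\chi:=\lambda^ke^{-\frac\ii6\Sigma'-\frac\ii2\sigma\theta_*+\ii\nu_i^+\theta_w}.
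\]
A cyclic shift of the lifted angles adds $2\pi$ to $\Sigma'$ and subtracts $1$ from $k$, so it leaves $\chi$ unchanged. Hence $\chi$ has modulus one and is determined by the arch. Apply Lemma~\ref{lem:mix} with spins $s-e_i/3$, and integrate over $w$. The other two holes need no exploration, and $\nu_i^++x(M-1,\sigma-\frac13)=x(M,\sigma)$. We take for $\alpha$ a subsequential limit, as $\delta\to0$, of the mean of $\alpha_i$ over $w$ divided by the value of $V$ at the $M$ marked points.

(d) We first study the annulus $\{e^{-T}<|u|<1\}$ with one marked point on the inner circle and none on the outer one. Give a configuration the germ $\sn(s_1)^\ell e^{-\frac\ii2s_1\theta_*}u^{s_1/2}\,du/u$. In the proof of Proposition~\ref{prop:cauchy} only Case 1 arises, so the integrals over the two circles agree. Let $D(T)$ be the mean of $\E[\sn(s_1)^\ell e^{\frac\ii2s_1(\theta_w-\theta_*)}]$ over $w$ on the inner circle. The outer integral is given by Theorem~\ref{thm:asym}, and we obtain
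\begin{equation}\label{eq:D}
D(T)=(A(1,s_1)+o(1))\,e^{(s_1/2-3s_1^2/4)T}=(A(1,s_1)+o(1))\,e^{-x(0,s_1-1/3)T}\qquad(T\to\infty).
\end{equation}
If $s_1=0$, then $D(T)=1$ exactly.

Now return to $J_1$ and explore the $N$ interfaces from $B_2$ to $B_3$. By (F2), the event that they enter $\{|z|<\sqrt\ve\}$ costs an additional $\ve^{1/8-\eta}$ and is negligible. Off this event they have the same law as without $B_1$. Given them, the tail lies in a conformal annulus with $T=\log(R/\ve)+O(\sqrt\ve)$. Its uniformizing map differs from a similarity on $\partial B_1$ by a relative error $O(\sqrt\ve)$, and so does its derivative. The conditional integral is therefore $2\pi\ii\,\sfp_1\ve^{s_1/2}(D(T)+O(\sqrt\ve))$. Also $\Sigma_2=\Theta_2$ and $\Sigma_3=\Theta_3+\pi N$.

If $s_1<0$, the weights $e^{-\frac\ii2s_i\Theta_i}$ for $i=2,3$ are positive, and the claim follows from~\eqref{eq:D} and Lemma~\ref{lem:tail}. If $s_1=0$, then $s_2=s_3$. The sum $\Theta_2+\Theta_3$ is the annulus winding in the coordinate $z-1$, up to $O(\ve)$, so Theorem~\ref{thm:asym} gives $A(N,s_2)$.
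\end{proof}

\subsection{Proof of Propositions~\ref{prop:shift} and~\ref{prop:base}}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
In situation (A), equation~\eqref{eq:sum} and Lemma~\ref{lem:bdy} give $I_l+J_i\to0$. Let $m$ be the third index, and put
\[
W^+=W(j+e_i+e_m,s+e_l/3),\qquad W^-=W(j+e_i,s-e_i/3).
\]
To collect the phases, write $\{i,l\}=\{n-1,n\}$. For both orders of $i$ and $l$, equation~\eqref{eq:q} and the definitions give
\[
\frac{\sfq_l}{\sfp_i}=-e^{\pi\ii(a_n-1/6)}K_{il},\qquad j_{l-1}+j_{i-1}=M_n-1 .
\]
The phase in $\wt W^+$ divided by the phase in $\wt W^-$ is $\exp(-\frac{\pi\ii}2(s_n+M_{n-1}/3))$. Along a subsequence on which $\alpha$ converges, we obtain
\begin{equation}\label{eq:raw}
e^{\pi\ii(1-M_i)/6}K_{il}\,W^+=\alpha\,W^-,
\end{equation}
where $\alpha$ depends only on $(i,M_i,s_i)$. By the functional equation of $g$,
\[
K_{il}=\frac{\Gamma(2a_i)\Gamma(2a_l+1)}{\prod_\pm\Gamma(\frac12+a_i+a_l\pm a_m)}=\Gamma(2a_i)\Gamma(2a_l+1)\frac{c(a-e_i/3)}{c(a+e_l/3)}=\frac{\Gamma(2a_i)}{\Gamma(2a_i+\frac13)}\cdot\frac{W_0^-}{W_0^+},
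\]
where $W_0^\pm$ are the corresponding values of $W_0$.

Rename $(j+e_i,s-e_i/3)$ as $(j,s)$. Then~\eqref{eq:raw} says the following. For admissible $j$ with $j_i\ge1$, for $m\ne i$, and for almost every $s\in(-\frac1{100},0)^3$,
\[
\varphi(j+e_m,s+v_m)=\varkappa_i(N_i,s_i)\,\varphi(j,s),
\]
where $\varkappa_i$ depends only on the displayed arguments.

Given $p,q\ge1$, take $j_l=p$, $j_i=q$ and $j_m=0$. The relation then holds for both $i$ and $l$. Since $\varphi(j,\cdot)$ is holomorphic and nonzero at $0$, we get $\varkappa_i(p,s_i)=\varkappa_l(q,s_l)$ for almost every $s$. So all these functions equal one constant $\varkappa$ almost everywhere. For every admissible $j$ and every $m$, some $i\ne m$ has $j_i\ge1$. The proposition follows by analytic continuation, and $\varkappa\ne0$ because $\varphi(j+e_m,\cdot)$ does not vanish identically.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
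In situation (B) we have $I_1+J_1\to0$. Equation~\eqref{eq:q} expresses $\sfq_1$ through $\sfp_2$, and expresses $\sfq_3$ through both $\sfp_1$ and $\sfp_2$. This gives
\[
\frac{\sfq_1}{\sfp_1}=-\lambda^{-1}e^{\pi\ii(\nu_1^++\nu_2^++\nu_3^-)}\frac{K_{21}K_{13}}{K_{23}}
=-e^{\frac{\pi\ii}2(s_1+s_2-s_3)}\,\Gamma(2a_1)\Gamma(2a_1+1)\frac{c(a-e_1/3)}{c(a+e_1/3)}.
\]
By Lemma~\ref{lem:bdy}(b), $I_1\to-\sfp_1e^{-\pi\ii Ns_3/2}U_N(s)$. Lemma~\ref{lem:bdy}(d) now gives (ii) for generic $s$. It also gives (i) for small $\sigma<0$, and then for all $\sigma$ by analyticity.

In (ii), genericity can fail only if $2a_2$ or $2a_3$ is a positive integer. The forms $f_i^+$ are still defined there. Relation~\eqref{eq:upper}, Lemma~\ref{lem:lower} and the formula for $\sfq_1/\sfp_1$ hold by continuity. The forms $f_2^-$ and $f_3^-$ may contain a logarithm, but they enter only the error terms. So (ii) holds in this case too.

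For (iii), take the annulus $\{\ve<|z|<1/\ve\}$, with two marked points of angles $\theta^1$ on the inner circle and one on the outer circle. If the tail starts on the outer circle, assign the germ $0$. Otherwise choose real representatives $\theta_*$ and $\theta'$ of the inner angles of the tail and of the other interface. Assign the germ
\[
\lambda^{k}e^{-\frac\ii6(\theta_*+\theta')}z^{1/3}\frac{dz}z,\qquad k=\Big\lceil\frac{\theta_*-\theta'}{2\pi}\Big\rceil,
\]
with $z^{1/3}$ continued along the tail from $\arg z=\theta_*$. This does not depend on the representatives. It satisfies~\eqref{eq:triple} by Cases 1 and 3 in the proof of Proposition~\ref{prop:cauchy}. Summing over the vertices with $|v|>1$ shows that the integrals over $|z|=1$ and $|z|=1/\ve$ agree.

On the outer circle, let $\phi\in(0,2\pi)$ be the angle from the marked point to $w$. Since $x(2,\frac13)=\frac13$, Theorem~\ref{thm:asym} shows that the integrand is
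\[
\ve^{1/3}\big(e^{-\pi\ii/6}A(2,\tfrac13)V(\theta^1)(1-e^{\ii\phi})^{1/3}+o(1)\big)\,\ii\,d\phi .
\]
On the unit circle, rotate $w$ to $z_2=1$; the weight is invariant under rotations. By (F2), $w$ is the limit of a small hole with one marked point. With lifted angles we have $k=0$ and $\theta_*+\theta'=\Theta_1+\pi$. So by Theorem~\ref{thm:asym} the integrand is
\[
\ve^{1/3}\big(e^{-\pi\ii/6}W((0,1,1),e_1/3)V(\theta^1)+o(1)\big)\,\ii\,d\arg w .
\]
The mean of $(1-e^{\ii\phi})^{1/3}$ is $1$, and (iii) follows.
\end{proof}

\appendix

\section{Continuity in the holes}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:lip}]
The holes have diameters bounded below and lie in $\{|u_i|\le\frac1{25}\}$. So their complements are conformally equivalent to circle domains in a compact family, in which the gaps between marked points are comparable to the gaps between their angles. The bound $|Z|\le C$ follows from (F3). For the second bound we may assume that $d/r$ is small.

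Define a map from the first domain to the second as follows. It equals $f_i'\circ f_i^{-1}$ on $\{|u_i|\le\frac18\}$, it is the identity where all $|u_i|\ge\frac14$, and it interpolates smoothly in between. This map is $(1+Cd)$-quasiconformal and preserves marked points and lifted angles. The induced map between the circle domains extends by repeated reflection to a $(1+Cd)$-quasiconformal map of the sphere. After a M\"obius normalization it is within $Cd$ of the identity~\cite{AB60}. So we may assume that both domains are bounded by circles, and that their circles and marked points are within $Cd$ of each other.

Pass from one lattice domain to the other in $O(1/d)$ steps. Each step changes the graph, or moves one marked point, inside a disk $U$ of radius $Cd$ centered on the boundary. Consecutive loop models can be coupled to agree outside $U$. Let $\varrho\ge d$ be comparable to $d$ plus the distance from $U$ to the nearest marked point.

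If a step changes the pairing or a homotopy class, then at least four strands go from $U$ to a distance of order $\varrho$. Indeed, if there were only two, they would be joined to each other both before and after the step. (This condition is empty when $\varrho$ is of order $d$.) If $\varrho$ is much smaller than $r$, then in addition at least three strands go from distance $C\varrho$ of the marked point to distance $r/C$, since a single one would have to end at that point. By (F2), the probability of a change is at most
\[
C(d/\varrho)^{2-\eta}\min(1,\varrho/r)^{1-\eta}.
\]
There are $O(1)$ steps for each value of $\lfloor\varrho/d\rfloor$. So the sum over all steps is at most $Cd^{1-3\eta}/r$.

When no step makes a change, the two weights in~\eqref{eq:Z} are equal. These weights have moments of all orders by (F3), and H\"older's inequality finishes the proof. The same argument applies to two holes.
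\end{proof}

\end{document}
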